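\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\uZ}{\underline{\mathbb Z}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sl}{\operatorname{Sl}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\MSU}{MSU_{\RR}}
\newcommand{\sD}{\mathcal D}
\newcommand{\sG}{\mathcal G}
\newcommand{\sN}{\mathcal N}

\begin{document}

\title{Immersions of orientable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed orientable smooth manifold of dimension $n\ge 10$, where $n\equiv 2,3$ mod $4$. Real cobordism methods show that $M$ immerses in $\RR^{2n-\alpha(n)-1}$. This is one dimension below Cohen's bound for arbitrary manifolds, and it is best possible.
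\end{abstract}
\maketitle

\section{The normal bundle of an orientable manifold}
\subsection{Statement of the problem}
Let $M$ be a closed connected smooth manifold of dimension $n$, and let $\alpha(n)$ be the number of ones in the binary expansion of $n$. By Cohen's theorem \cite{Cohen}, $M$ immerses in $\RR^{2n-\alpha(n)}$. The standard examples showing that this is sharp are products of real projective spaces, and they are not orientable. Hopkins asked what the corresponding result is for orientable manifolds; see \cite{DW}.

The primary obstructions are known by work of Massey and Peterson \cite{MasP} and Papastavridis \cite{Pap}. In the formulation of Davis and Wilson \cite[thm.~1.1]{DW}, the largest $c$ for which some closed orientable $n$-manifold has a nonzero normal Stiefel--Whitney class $\bar w_c$ is $n-\alpha(n)$ if $n\equiv1$ mod $4$, and $n-\alpha(n)-1$ otherwise. So Cohen's bound remains sharp when $n\equiv 1$ mod $4$. In the other dimensions one question is left:
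\begin{itemize}
\item[-] does every closed orientable $n$-manifold immerse in $\RR^{2n-\alpha(n)-1}$?
\end{itemize}
Evaluating higher order cohomology operations, as in \cite{MahP} and \cite{Randall}, gives immersions in dimension $2n$ minus a small constant. Here the number of obstructions grows with $\alpha(n)$.

\begin{thm}\label{thm-main}
If $n\ge10$ and $n\equiv 2$ or $3$ mod $4$, then every closed orientable smooth $n$-manifold immerses in $\RR^{2n-\alpha(n)-1}$.
\end{thm}

With the results just quoted, this determines the least Euclidean space in which all closed orientable $n$-manifolds immerse, for every $n\ge 9$ not divisible by $4$. The dimensions divisible by $4$ are not settled here; see remark~\ref{rem-left}.

The proof of theorem~\ref{thm-main} is completed in section~\ref{sec-bordism} and does not use Cohen's theorem. The plan is as follows. The complete obstruction to an immersion is the image of the fundamental class of $M$ in a certain Tate spectrum. We approach it through a tower made from Real cobordism, in which a class of dimension $n$ tends to lift by $\alpha(n)$ stages. For this to work, the cobordism of $M$ must satisfy a vanishing condition, which we deduce from power operations. Orientability then allows us to remove the twist by the normal bundle, and integral Brown--Gitler spectra supply the last dimension.

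\subsection{A class in a Tate spectrum}
We work with genuine $C_2$-spectra. Write $\sigma$ for the sign representation, $\rho=1+\sigma$ for the regular representation and $\Phi$ for geometric fixed points. Ordinary spaces and spectra are given the trivial action. In an expression like $(\tau_{\le q}X)^{tC_2}$, the Postnikov truncation is applied to the underlying spectrum with its action.

Let $\nu$ be a normal bundle of $M$ of large rank $\ell$, and put
\[ X_M=S^{-\ell\rho}\wedge M^{\nu\otimes\rho}. \]
Then $\Phi X_M=\Sigma^{-\ell}M^\nu$, and the Pontryagin--Thom collapse gives $[M]\in\pi_n\Phi X_M$.

\begin{lem}\label{lem-tate}
Let $n=k+q+1$ with $q\ge0$ and $n<2k$. If $[M]$ maps to zero in $\pi_n(\tau_{\le q}X_M)^{tC_2}$, then $M$ immerses in $\RR^{n+k}$.
\end{lem}

\begin{proof}
By \cite{Hirsch} we need $\ell-k$ independent sections of $\nu$. Since $n<2k$, these exist if and only if the equivariant stable cohomotopy Euler class of $\nu\otimes\sigma$ vanishes on $M\times S((\ell-k)\sigma)$; see \cite[\S2]{Crabb}. Atiyah duality identifies the Euler class on $M$ with
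\[ [M]\in\pi_n\Phi X_M\cong\pi_n^{C_2}(S^{\ell\sigma}\wedge X_M). \]
The vanishing condition says that this element comes from $\pi_n^{C_2}(S^{k\sigma}\wedge X_M)$. Equivalently, its boundary in $\pi_{n-1}(S^{k\sigma}\wedge X_M)_{hC_2}$ is zero. That group does not change when $X_M$ is replaced by $\tau_{\le q}X_M$. So the boundary map factors through $\pi_n(\tau_{\le q}X_M)^{tC_2}$.
\end{proof}

The Tate spectrum in the lemma is unaffected by localization at $2$. \emph{From now on all spectra are localized at $2$.} Let $R=MU_\RR$ be the Real cobordism spectrum, a commutative $C_2$-ring spectrum with $\Phi R=MO$. We use its standard properties as found in \cite{HuKriz} and \cite{HHR}. In particular $\pi^{C_2}_{*\rho}R=MU_{2*}$ is a polynomial ring on classes $m_i$ of degree $i\rho$, for $i\ge1$. The classes $\Phi m_i$ with $i+1$ not a power of $2$ are polynomial generators of $MO_*$.

\section{Unstable comodules}
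\subsection{A vanishing line}
Let $L=MU^*$, graded by \emph{weight}, which is half the cohomological degree. So $L$ lives in weights $\le0$. Let $v_i\in L$ be the usual classes, of weight $1-2^i$, with $v_0=2$, and put $I_h=(v_0,\dots,v_{h-1})$. By a \emph{comodule} we mean a graded $MU_*MU$-comodule which is finitely presented over $L$. All elements and all series in the variable $t$, of weight $1$, are homogeneous.

By Landweber \cite{Landweber}, a comodule $N$ has a finite filtration whose quotients are shifts of modules $L/I_h$. Hence the $2$-series $[2](t)$ acts injectively on $N((t))$, and the functor
\[ N\mapsto N\{t\}:=N[[t]]/[2](t) \]
is exact. Also, the annihilator of a nonzero primitive element has radical $I_h$, with $h$ bounded in terms of $N$.

Let $\vartheta$ be the total Landweber--Novikov operation belonging to the power series $y(y+_Ft)/t$ in $y$. For $x\in N$ of weight $j$ put $S(x)=t^j\vartheta(x)\in N((t))$. Then $S$ doubles weights, $S(rx)=S(r)S(x)$, and $S(x)=t^jx$ if $x$ is primitive. For $r\in L$ the power operation of \cite{Quillen} gives $P(r)\in L\{t\}$. It has constant term $r^2$ and agrees with $S(r)$ when $t$ is inverted.

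\begin{defn}
A comodule $N$ is \emph{unstable} if it has an additive map $P\colon N\to tN\{t\}$ which doubles weights, satisfies $P(rx)=P(r)P(x)$, and agrees with $S$ when $t$ is inverted.
\end{defn}

The next lemma is a variant of the unstable filtration theorem of Boardman, Johnson and Wilson \cite[\S21]{BJW}. For algebraic cobordism the corresponding statement was conjectured by Vishik \cite{Vishik} and proved by Sechin \cite{Sechin}. We need it under our own hypotheses, so we give a proof.

\begin{lem}\label{lem-line}
If $N$ is unstable, then $\Tor^L_s(N,\FF_2)$ is concentrated in weights $\ge s$.
\end{lem}

\begin{proof}
Call an element $x$ of weight $j\ge1$ \emph{good} if it is nonzero and primitive and $P(x)=t^jx$. Then $N/Lx$ is again unstable. We show that a nonzero $N$ contains a good element with annihilator $I_h$ and weight $j\ge2^h-1$, for some $h$. This is enough. The part of $N$ in positive weights is finitely generated over $\ZZ_{(2)}$, so repetition gives a finite filtration with quotients $Lx$ of this kind. By the Koszul resolution, $\Tor_s^L(Lx,\FF_2)$ vanishes for $s>h$ and lies in weights $\ge j-\sum_{i<h}(2^i-1)\ge h$.

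First, good elements exist. Let $j_0$ be the top weight of $N$, and take $e$ of that weight and not divisible by $2$. It is primitive. Lift $P(e)$ to $\tilde P(e)\in tN[[t]]$ and write $t^{j_0}e-\tilde P(e)=[2](t)\Psi$. For weight reasons $\Psi\in t^{j_0-1}N[[t]]$. If $j_0\le0$, the coefficient of $t^{j_0}$ shows that $e$ is divisible by $2$. Therefore $j_0\ge1$ and $e$ is good.

Now let $e$ be any good element, of weight $j_0$, for which the radical $I_h$ of the annihilator is as large as possible. If $h=0$ we are done, so let $h\ge1$. Give $v_i$ the \emph{order} $2^h-2^i$ for $i<h$, and give $t$ order $1$. Let $J^c\subset L$ be the ideal generated by the monomials in $v_0,\dots,v_{h-1}$ of order $\ge c$. It is an invariant ideal. A series has order $\ge c$ if its coefficient at $t^a$ lies in $J^{c-a}$ for all $a$.

A series in $L((t))$ of weight $a$ is divisible by $t^a$. The coefficients of $[2](t)$ lie in $(v_0,v_1,\dots)$, so $[2](t)$ has order $\ge2^h$. For $i<h$ choose lifts $\tilde P(v_i)\in L[[t]]$ and write
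\[ S(v_i)=\tilde P(v_i)+[2](t)\Psi_i . \]
Then $\Psi_i$ is divisible by $t^{1-2^{i+1}}$. The coefficients of $S(v_i)$ lie in $I_{i+1}$. It follows that $S(v_i)$ and $\tilde P(v_i)$ have order $\ge(2^h-2^i)+(1-2^i)$, the sum of the order and the weight of $v_i$.

Let $c$ be maximal with $J^ce\ne0$. Choose a monomial $r$ of order $c$ such that $x=re$ is nonzero and of top weight $j$ in $J^ce$. Then $x$ is primitive and $I_hx=0$. Let $\tilde P(r)$ be the product of the series $\tilde P(v_i)$ over the factors of $r$. Expanding $S(r)-\tilde P(r)$ and multiplying by $t^{j_0}e$ gives
\begin{equation}\label{eqn-theta}
t^jx=t^{j_0}\tilde P(r)e+[2](t)\Theta ,
\end{equation}
where the coefficient of $\Theta$ at $t^{j-2^h+a}$ lies in $J^{c-a}e$. This coefficient is zero for $a<0$. It is also zero for $a=0$, having weight $j+2^h-1>j$. Thus $\Theta$ is divisible by $t^{j+1-2^h}$.

Put $v=v_{h-1}$. We have $P(vx)=0$ and $S(v)x=0$. Multiplying (\ref{eqn-theta}) by $\tilde P(v)$ and cancelling $[2](t)$, we find
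\begin{equation}\label{eqn-integral}
t^j\Psi_{h-1}x+\tilde P(v)\Theta\ \in\ N[[t]] .
\end{equation}
Consider the coefficient at $t^{j+1-2^h}$. The second summand contributes an element of $v^2J^{c-1}e=0$. The first contributes an odd multiple of $x$. For $h\ge2$ this holds because, modulo $I_{h-1}$, we have $S(v)=t^{1-2^{h-1}}v$ and $[2](t)=vt^{2^{h-1}}+\cdots$. For $h=1$ it holds because $S(2)-\tilde P(2)$ has constant term $-2$.

So (\ref{eqn-integral}) forces $j\ge2^h-1$. Then $\Theta\in N[[t]]$, and (\ref{eqn-theta}) says that $x$ is good. Its annihilator is $I_h$ by the choice of $h$.
\end{proof}

\subsection{Real cobordism of a finite complex}
For a finite pointed $C_2$-complex $Y$ put
\[ N^e(Y)=\bigoplus_j\tilde R^{j\rho+e}(Y), \]
with the $j$-th summand in weight $j$. These are comodules. Finite presentation follows by induction on cells from the coherence of $L$, starting with $N^0(S^0)=L$ and the cofibration $C_{2+}\to S^0\to S^\sigma$. The comodules $N^0(C_{2+}\wedge Y)$ and $N^1(C_{2+}\wedge Y)$ are the even and odd parts of $\widetilde{MU}{}^*(Y)$.

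We recall the power operation, for $e=0,1$. Let $\lambda$ be the sign representation of $\Sigma_2$ and let $B=S(\infty\lambda\otimes\rho)/\Sigma_2$. This is the circle bundle of the square of the tautological Real line bundle on $\mathbb CP^\infty$. The Gysin sequence gives $N^e(Y\wedge B_+)=N^e(Y)\{t\}$, where $t$ is the Euler class of $\lambda\otimes\rho$. For $x\in N^e(Y)$ of weight $j$, form the extended square and restrict it to the diagonal. Multiply by the Euler class of $e\lambda\otimes\sigma$ and apply the Thom isomorphism for $(j+e)\lambda\otimes\rho$. The result is an element $P(x)\in N^e(Y)\{t\}$.

This operation is natural for maps of $C_2$-spaces and satisfies $P(rx)=P(r)P(x)$. When $t$ is inverted we have Quillen's formula
\[ P(x)=t^{j+e}\vartheta(x). \]
Indeed $x$ is represented by a map $S^{a\rho}\wedge Y\to S^e\wedge MU_\RR(a+j)$. The operation multiplies the universal Thom class by $\prod(y_i+_Ft)$, where the $y_i$ are the Chern roots, and it multiplies the suspension classes of $S^\rho$ and $S^1$ by $t$.

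If $Y$ is a suspension, products vanish, so $P$ is additive and has no constant term. In that case $N^0(Y)$ is unstable, and $N^1(Y)$ becomes unstable when all its weights are raised by one.

\begin{lem}\label{lem-space}
Let $Y$ be a connected finite complex with trivial action. Let $N$ be $N^e(Y)$ or $N^e(C_{2+}\wedge Y)$ with $e=0,1$, or the cokernel of the restriction $N^0(Y)\to N^0(C_{2+}\wedge Y)$. Then $\Tor_s^L(N,\FF_2)$ is concentrated in weights $\ge s$.
\end{lem}

\begin{proof}
We may assume that $Y$ has one vertex and based attaching maps. We omit the factor $C_{2+}$ from the notation. Filter $N$ by the skeleta $Y^p$. The quotients have the form $N''/N'$ with
\[ N'\subset N''\subset K=N^e(Y^p/Y^{p-1}),\qquad p\ge1. \]
By exactness of $N\mapsto N\{t\}$, images and preimages under maps of $C_2$-spaces take subcomodules preserved by $P$ to subcomodules preserved by $P$. Both $N'$ and $N''$ arise in this way. For $e=0$, including the case of the cokernel, $N''/N'$ is therefore unstable and lemma~\ref{lem-line} applies.

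For $e=1$ use the exact sequence
\[ \Tor^L_{s+1}(K/N'',\FF_2)\to\Tor^L_s(N''/N',\FF_2)\to\Tor^L_s(K/N',\FF_2). \]
The comodule $K/N''$ is unstable after raising weights by one, so the left-hand term lies in weights $\ge s$. On the other hand $K=N^0(\bigvee S^{p-1})$, and $N'$ is the image of $N^0(Y^{p-1})$ under the attaching map. So for $p\ge2$ the comodule $K/N'$ is unstable without any shift. For $p=1$ it is free on generators of weight $0$. In both cases the right-hand term lies in weights $\ge s$.
\end{proof}

\section{Binary digits in the slice filtration}
\subsection{Cells}
Filtered objects are sequences $\cdots\to E_{i+1}\to E_i\to\cdots$ indexed by $\ZZ$, with Day convolution as tensor product. Put $E(j)_i=E_{i-j}$, and in the equivariant case $E\langle j\rangle=S^{j\rho}\wedge E(j)$. The even part of the slice filtration,
\[ (\Sl E)_i=S^{i\rho}\wedge\tau_{\ge0}(S^{-i\rho}\wedge E), \]
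is a lax symmetric monoidal functor from $C_2$-spectra to filtered $C_2$-spectra. The slice theorem \cite{HuKriz,HHR} says that $\gr\Sl R$ is free over $H\uZ$ on the monomials in the $m_i$.

A \emph{fixed cell} of type $(j,s)$ is the module $\Sigma^s(\Sl R)\langle-j\rangle$. Its smash product with $C_{2+}$ is a \emph{free cell} of that type.

\begin{defn}\label{defn-index}
A finite $C_2$-spectrum $X$ has \emph{index $b$} if
\begin{itemize}
\item[-] $\Tor_s^L(MU^*X,\FF_2)$ lies in cohomological degrees $\ge2s$, for all $s$;
\item[-] the $\Sl R$-module $\Sl F(X,R)$ is built from finitely many cells, and the fixed cells among them satisfy $j-s\ge b$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem-index}
A retract $X$ of the suspension spectrum of a finite complex with trivial action has index $-1$. So does $X_M$.
\end{lem}

\begin{proof}
The Thom isomorphism $F(X_M,R)\simeq F(M_+,R)$ reduces the second statement to the first. The conclusions of lemma~\ref{lem-space} hold for $S^0$ and pass to sums and retracts. They give the first condition in definition~\ref{defn-index}.

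Put $\sN=\Sl F(X,R)$. It is constant in very negative filtration. Let
\[ H_j=S^{j\rho}\wedge\gr^{-j}\sN,\qquad K_j=S^{j\rho}\wedge\big(\gr\sN/(m_1,m_2,\dots)\big)^{-j}. \]
Each $K_j$ is a connective $H\uZ$-module of finite type. It is represented by a minimal complex of sums of the projectives $\uZ$ and $\uZ[C_2]$. We bound the length of this complex.

The underlying spectrum of $H_j$ has $\pi_0=MU^{2j}X$ and $\pi_1=MU^{2j-1}X$, and no other homotopy groups. By lemma~\ref{lem-space} and the Koszul spectral sequence, the underlying spectrum of $K_j/2$ has no homotopy above degree $j$.

Next apply the functor $\Gamma=(S^{-\sigma}\wedge-)^{C_2}$, the fiber of the restriction map. From the definition of $\Sl$ we get
\[ \pi_0\Gamma H_j=R^{(j-1)\rho+1}X,\qquad \pi_{-1}\Gamma H_j=\operatorname{coker}(R^{j\rho}X\to MU^{2j}X), \]
and the other homotopy groups vanish. Here we use that $S^\sigma$ is connective, and that $S^{\sigma+i}=S^\rho\wedge S^{i-1}$ has no nonzero maps to $H_j$ for $i\ge1$. By lemma~\ref{lem-space} again, $\Gamma K_j/2$ has no homotopy above degree $j-1$.

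Now $\Gamma H\uZ=0$ and $\Gamma H\uZ[C_2]=\Sigma^{-1}H\ZZ$. By minimality the dimension of $\pi_{s-1}(\Gamma K_j/2)$ is the number of summands $\uZ[C_2]$ in degree $s$. So there are none for $s>j$. The differentials between summands $\uZ$ are even. A summand $\uZ$ in degree $s\ge j+2$ would therefore survive in the underlying homotopy of $K_j/2$. So the complex has length $\le j+1$. In particular only finitely many $K_j$ are nonzero.

Finally we lift these complexes to a cell structure, by induction on $s$. Suppose that $\sN'$ is the cofiber of the cells constructed so far, and that all $S^{-i\rho}\wedge\sN'_i$ are $s$-connective. The $s$-th homotopy Mackey functor of the corresponding $\bigoplus_j K'_j$ is the quotient of $\bigoplus_i\underline\pi_{i\rho+s}\sN'_i$ by $(m_1,m_2,\dots)$. Lift its minimal generators and attach cells accordingly. By Nakayama's lemma the connectivity goes up by one. The process stops with cofiber zero, and all cells used have $s\le j+1$.
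\end{proof}

\begin{lem}\label{lem-susp}
If $X$ has index $b$ and $MU^*X$ is concentrated in even degrees, then $\Sigma X$ has index $b+1$.
\end{lem}

\begin{proof}
The condition on $\Tor$ is clear. Let $E=S^{-i\rho}\wedge F(\Sigma X,R)$. Its underlying $\pi_0$ vanishes. So $S^{-\sigma}\wedge\tau_{\ge0}E$ is connective, as one checks on the underlying spectrum and on geometric fixed points, and it equals $\tau_{\ge0}(S^{-\sigma}\wedge E)$. This means that
\[ \Sl F(\Sigma X,R)\simeq\Sigma^{-1}\big(\Sl F(X,R)\big)(-1). \]
By the cofiber sequence $S^{-\rho}\to S^{-1}\to C_{2+}\wedge S^{-1}$, a fixed cell of type $(j,s)$ for $X$ gives a fixed cell of type $(j+1,s)$ and a free cell for $\Sigma X$. Free cells give free cells.
\end{proof}

\subsection{The lifting lemma}
Call a $C_2$-spectrum $E$ \emph{pure of order $c\ge0$} if $R\wedge E$ is a sum of $R$-modules $S^{e\rho}\wedge R$ with $e\ge c$. The sphere $S^0$ and the Real Thom spectrum $\MSU$ are pure of order $0$. The cofiber $\MSU/S^0$ is pure of order $2$, and $S^{j\rho}\wedge R$ is pure of order $j$. Note that $\Phi\MSU=MSO$.

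Let $E$ be pure of order $c$ and let $X$ have index $b$. Write $R^q=R^{\wedge(q+1)}$ for the usual cosimplicial ring, and put
\[ \sG^q=\Hom_{\Sl R^q}\big(\Sl F(X,R^q),\,\Sl(R^q\wedge E)\big). \]
The ring $R^q$ is free over each of its factors $R$, so $\Sl F(X,R^q)$ is obtained from $\Sl F(X,R)$ by base change along any of them. Hence $\sG^\bullet$ is a cosimplicial filtered $C_2$-spectrum. It is natural in $E$ and $X$, and it has pairings in the variable $E$. The construction is a dual form of the filtered models of motivic spectra in \cite{GIKR} and \cite{BHS}.

If $\sD$ is the $\Sl R$-linear dual of $\Sl F(X,R)$, then $\sG^q=\sD\otimes_{\Sl R}\Sl(R^q\wedge E)$. Therefore the normalized $q$-th term, the total fiber of the codegeneracies, has the form
\begin{equation}\label{eqn-normal}
\bigoplus\sD\langle e\rangle,\qquad e\ge c+q .
\end{equation}
Fix an integer $q_0\ge\dim M$ and let $\Tot$ mean the partial totalization up to degree $q_0$, a finite limit. We get a tower of $C_2$-spectra
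\[ Z_w=\Tot\sG^\bullet_w\ \longrightarrow\ Z=\Tot(R^\bullet\wedge E\wedge X). \]

\begin{lem}\label{lem-conn}
The underlying spectrum of $Z_w$ is $(w+c)$-connective. If $\Tor^L_s(MU^*X,\FF_2)$ lies in degrees $\ge s+\delta$ for all $s$, then it is also $\delta$-connective.
\end{lem}

\begin{proof}
Forget the group action. Then $\gr\Sl F(X,R)$ has homotopy $MU^*X$, with $MU^iX$ in filtration $-\lceil i/2\rceil$. It is built from free modules indexed by a basis of a subquotient of $\Tor^L_*(MU^*X,\FF_2)$. A class of degree $i$ in $\Tor_s$ gives a generator of $\gr\sD$ in filtration $\lceil i/2\rceil$ and in dimension $i-s\ge\lceil i/2\rceil$. The $m_a$ raise dimension twice as fast as filtration. So $\gr^w\sD$ is $w$-connective, and under the extra hypothesis $\delta$-connective. The same holds for $\sD_w$, because $\sD$ is a finite cell module. Now use (\ref{eqn-normal}).
\end{proof}

We turn to geometric fixed points. Put $A^q=\Phi\Sl R^q$ and $G^q=\Phi\sG^q$. Let $W^q$ be the filtered ring $i\mapsto\tau_{\ge i}\Phi R^q$. Since $A^q_i$ is $i$-connective, there is a canonical map of filtered commutative rings $A^q\to W^q$. For a filtered spectrum $G$ let $G^{\ge w}$ be given by $i\mapsto G_{\max(i,w)}$. This is an exact functor, and it preserves module structures over $A^q$. Define
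\[ F^n=\Tot\,(G^\bullet\otimes_{A^\bullet}W^\bullet)_n,\qquad F^n_w=\Tot\,((G^\bullet)^{\ge w}\otimes_{A^\bullet}W^\bullet)_n,\qquad Q^n_w=F^n/F^n_w . \]
The filtered rings $A^q$ and $W^q$ have the same colimit $\Phi R^q$. Passing to the colimit over the filtration therefore gives compatible maps
\[ F^n\to\Phi Z,\qquad F^n_w\to\Phi Z_w . \]

\begin{lem}\label{lem-canon}
The map $F^n\to\Phi Z$ is an isomorphism on $\pi_n$.
\end{lem}

\begin{proof}
Because $\Sl F(X,R^q)$ is dualizable and $E$ is pure,
\[ G^q\otimes_{A^q}W^q=\Hom_{A^q}\big(\Phi\Sl F(X,R^q),\,\tau_{\ge*}\Phi(R^q\wedge E)\big). \]
The filtered module $\Sigma^n\Phi\Sl F(X,R^q)(n)$ is $i$-connective in filtration $i$. So it has the same space of maps to $\tau_{\ge*}\Phi(R^q\wedge E)$ as to the constant object $\Phi(R^q\wedge E)$. Thus the map in question is an equivalence on $\Omega^{\infty+n}$ in each cosimplicial degree, and hence after totalization.
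\end{proof}

In this way every $z\in\pi_n\Phi(E\wedge X)$ determines an element of $\pi_nF^n$, which we also call $z$. Its image in $\pi_nQ^n_w$ is the obstruction to lifting it to $F^n_w$.

\begin{lem}\label{lem-digits}
Let $E$ be pure of order $c$ and let $X$ have index $b$.
\begin{itemize}
\item[(i)] If $b+c\ge0$, or if $b+c\ge-1$ and $n$ is even, then $\pi_nQ^n_{\alpha(n)}=0$.
\item[(ii)] If $b+c\ge1$, then $\pi_{n+1}Q^n_{\alpha(n)}=0$.
\item[(iii)] If $b+c\ge2$, then $\pi_nQ^n_{\alpha(n)+1}=0$.
\end{itemize}
\end{lem}

\begin{proof}
Write $A=A^0$ and $W=W^0$. We have $W^q=A^q\otimes_AW$, compatibly with codegeneracies. So the tensor products can be formed over $A$. The functor $\Phi$ kills free cells, and it takes the dual of a fixed cell of type $(j,s)$ to $\Sigma^{j-s}A(j)$. Put
\[ \bar A=A/A^{\ge1}=A/(m_1,m_2,\dots). \]
By the slice theorem $A^{\ge e}/A^{\ge e+1}$ is a sum of copies of $\Sigma^e\bar A(e)$. Together with (\ref{eqn-normal}), this shows that $Q^n_w$ is built by sums and finitely many extensions from spectra
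\[ \Sigma^\psi(\bar A\otimes_AW)_{n-j},\qquad\psi\ge b+c,\quad j<w . \]

Now $\bar A\otimes_AW=W/(m_1,m_2,\dots)$. Dividing $W$ by the $m_i$ with $i+1$ not a power of $2$ leaves $H\FF_2$ in each filtration $\le0$, and zero in positive filtration. Dividing by $m_{2^a-1}$, for $a\ge1$, adds a copy shifted by $2^a$ in dimension and by $2^a-1$ in filtration. Consequently $\pi_u(\bar A\otimes_AW)_i$ vanishes unless $u\ge0$ is even and $u-\alpha(u)\ge i$.

It follows that $\pi_{n+\varepsilon}Q^n_w$ vanishes unless there are an even $u\ge0$ and an integer $\chi\ge b+c-\varepsilon$ such that
\[ n=u+\chi,\qquad\alpha(u)+\chi<w . \]
In cases (i) and (ii) we have $\chi\ge0$; when $n$ is even, parity excludes $\chi=-1$. Then $\alpha(n)\le\alpha(u)+\alpha(\chi)\le\alpha(u)+\chi$, which contradicts $w=\alpha(n)$. In case (iii) we have $\chi\ge2$, so $\alpha(\chi)\le\chi-1$, and this contradicts $w=\alpha(n)+1$.
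\end{proof}

\subsection{Removing the twist}
Keep $E$ and $X$ as above, write $\alpha=\alpha(n)$, and put $V=(\tau_{\le\alpha}Z_\alpha)^{tC_2}$.

\begin{defn}
A class $z\in\pi_n\Phi(E\wedge X)$ is \emph{negligible} if it has a lift to $\pi_nF^n_\alpha$ which maps to zero under $F^n_\alpha\to\Phi Z_\alpha\to V$.
\end{defn}

The negligible classes form a subgroup which is natural in $E$ and $X$. By lemma~\ref{lem-conn}, a class which lifts to $F^n_{\alpha+1}$ is negligible.

\begin{lem}\label{lem-untwist}
Let $M$ be oriented, of dimension $n$. Suppose that for $E=\MSU$ and $X=\Sigma^\infty M_+$ every class in $MSO_n(M)$ is negligible. Then $[M]$ maps to zero in $\pi_n(\tau_{\le\alpha}X_M)^{tC_2}$.
\end{lem}

\begin{proof}
For $E=\MSU$, base change gives
\[ \sG^q=\Hom_{\Sl(R^q\wedge E)}\big(\Sl(R^q\wedge F(X,E)),\,\Sl(R^q\wedge E)\big). \]
So all our constructions depend only on the $E$-module $F(X,E)$. As $\nu$ is oriented, $\nu\otimes\rho$ is a Real $SU$-bundle, and there is a Thom isomorphism $F(X_M,E)\simeq F(M_+,E)$. Hence the image of $[M]$ is negligible for the pair $(\MSU,X_M)$.

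We compare the pairs $(S^0,X_M)$ and $(\MSU,X_M)$. Let $Q'$ be the pushout of $F^n\leftarrow F^n_\alpha\to V$. A class is negligible exactly when it vanishes in $\pi_nQ'$, and there is a cofiber sequence $V\to Q'\to Q^n_\alpha$. Lemma~\ref{lem-conn}, applied to $\MSU/S^0$, shows that the two pairs have the same $\tau_{\le\alpha}Z_\alpha$ and so the same $V$. The cofiber of the comparison map on $Q'$ is therefore the spectrum $Q^n_\alpha$ of the pair $(\MSU/S^0,X_M)$. Its $\pi_{n+1}$ vanishes by lemma~\ref{lem-index} and lemma~\ref{lem-digits}(ii). So the comparison map is injective on $\pi_nQ'$, and $[M]$ is negligible for $(S^0,X_M)$.

In particular $[M]$ maps to zero in $\pi_n(\tau_{\le\alpha}Z)^{tC_2}$, where $Z=\Tot(R^\bullet\wedge X_M)$. The underlying fiber of $X_M\to Z$ is $(q_0+1)$-connective, so $\tau_{\le\alpha}Z\simeq\tau_{\le\alpha}X_M$.
\end{proof}

\section{Oriented bordism classes}\label{sec-bordism}
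\subsection{Carriers for integral homology classes}
In this subsection homology has coefficients in $\FF_2$ unless others are shown. We need the integral Brown--Gitler spectra of \cite{Shimamoto}, \cite{GJM} and \cite{CDGM}. For $m\ge0$ there is a finite spectrum $B_m$ with a map $B_m\to H\ZZ$ having the following properties. (The references work with $2$-completions, which makes no difference for finite complexes.)
\begin{itemize}
\item[(a)] The map identifies $H_*B_m$ with the span of the monomials of size $\le2m$ in $H_*H\ZZ=\FF_2[\zeta_1^2,\zeta_2,\zeta_3,\dots]$. Here $\zeta_i$ has degree $2^i-1$ and size $2^{i-1}$.
\item[(b)] For a finite complex $Y$ and $d\le4m+3$, the map $(B_m)_d(Y)\to H_d(Y;\ZZ_{(2)})$ is onto.
\item[(c)] The reduction $B_m\to H\FF_2$ factors through the Brown--Gitler spectrum $B(2m+1)$ of \cite{BG}.
\end{itemize}
We also use the theorem of Goerss and Lannes that the dual $\Sigma^{4m+2}DB(2m+1)$ is a retract of a suspension spectrum; see \cite{GLM}.

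For $d=4m+2$ or $4m+3$ put $T_d=\Sigma^dDB_m$. By (b), every class in $H_d(Y;\ZZ_{(2)})$ is the image of the top class under a stable map from $T_d$. By (a), the homology of $B_m$ ends in degree $4m-\alpha(m)$. So $T_d$ is $(\alpha(d)+1)$-connective. We need a sharper form of this. The calculation is close to Ravenel's for double loop spaces \cite{Ravenel}.

\begin{lem}\label{lem-even}
The module $MU^*T_{4m+2}$ is concentrated in even degrees. For both values of $d$, the group $\Tor^L_s(MU^*T_d,\FF_2)$ lies in degrees $\ge s+\alpha(d)+1$.
\end{lem}

\begin{proof}
The $E_2$-term of the Adams spectral sequence for $BP_*B_m$ is the homology of $\FF_2[v_0,v_1,\dots]\otimes H_*B_m$ under $\sum v_jQ_j$, where the $Q_j$ are the Milnor primitives. Introduce $\zeta_0$ of degree $0$ and size $1/2$. Then $H_*B_m$ is the part of size exactly $2m$ in $\FF_2[\zeta_0^4,\zeta_1^2,\zeta_2,\dots]$. The sum of our complexes over all $m$ is the Koszul complex, over the ring $\FF_2[v_0,v_1,\dots][\zeta_0^4,\zeta_1^2,\zeta_2^2,\dots]$, of the elements
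\[ r_i=\sum_{j=1}^iv_{j-1}\zeta_{i-j}^{2^j},\qquad i\ge2 . \]

This sequence is regular. By flatness it suffices to check that $r_1,\dots,r_p$ is regular in $\FF_2[v_0,\dots,v_{p-1},\zeta_0,\dots,\zeta_{p-1}]$. If $v_a$ and $\zeta_{a'}$ are the first nonzero coordinates of each kind at a point, and $a+a'<p$, then $r_{a+a'+1}\ne0$ there. So the common zero set has codimension $p$, as required.

Hence the $E_2$-term lies in even stems and the spectral sequence collapses. The complex is a free resolution of the associated graded module of $BP_*B_m$. It follows that a nonzero class in $\Tor_s^{BP_*}(BP_*B_m,\FF_2)$ has internal degree at most $4m-\alpha(m)-s$. The same holds for $MU$. Now use $MU^iT_d=MU_{d-i}B_m$ and $d-4m+\alpha(m)=\alpha(d)+1$.
\end{proof}

\begin{lem}\label{lem-spacelike}
For $d=4m+2$, the spectrum $T=T_d$ is a retract of the suspension spectrum of a finite complex.
\end{lem}

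\begin{proof}
Let $Y=\Omega^\infty T$. We show that some class in $H_d(Y;\ZZ_{(2)})$ maps to a generator of $H_d(T;\ZZ_{(2)})$. This is enough. Such a class comes from a finite complex $Y'$, and (b) gives a composite $T\to\Sigma^\infty Y'\to T$ which is nonzero on the top mod $2$ homology class. That class generates $H_*T$ under the Steenrod algebra, so the composite is an equivalence.

By (c) and the theorem of Goerss and Lannes, the top mod $2$ class comes from $H_dY$. So $H_*Y\to H_*T$ is onto. The spectral sequence of \cite[\S1]{KM} then collapses. Thus $H_*Y$ is the free commutative algebra with Dyer--Lashof operations on any set of lifts of a basis of $H_*T$.

By (a), $H_*T$ has a basis consisting of the top class and pairs $y_i,\beta y_i$ of lower degree. Lift the $y_i$ to $H_*Y$, and lift the $\beta y_i$ to the Bocksteins of those lifts. Let $U\subset H_*Y$ be the subalgebra with Dyer--Lashof operations which they generate. As an algebra with these operations and $\beta$, it is the homology of $\Omega^\infty\Sigma^\infty$ of a wedge of mod $2$ Moore spaces.

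The Bockstein spectral sequence $E^rU$ of that space is described in \cite[I.4]{CLM}. For $r\ge2$, the algebra $E^rU$ is generated by classes $y^{2^{r-1}}$ with $y$ of even degree, and their $r$-th Bocksteins. So its generators have degrees $\equiv0$ or $3$ mod $4$. The differentials are given by formulas valid in every infinite loop space. Hence there is a map of spectral sequences $E^rU\to E^rY$.

We claim that this map is bijective in degrees $<d$, and that $E^r_dY$ is spanned by its image and one class $x$ which maps to the top class of $T$. The image of $E^r_dU$ maps to zero in $E^r_dT$. The claim holds for $r=1$. Suppose it holds for $r$. Then $\beta_rx$ is a cycle in $E^r_{d-1}U$ and so defines a class in $E^{r+1}_{d-1}U$. Through degree $d$ the image of $E^rU$ is closed under the coproduct, so $E^{r+1}U$ is a Hopf algebra in degrees $<d$. Our class is primitive, because the reduced coproduct of $x$ involves only that image. A primitive of odd degree is zero or indecomposable \cite{MM}. Since $d-1\equiv1$ mod $4$, it is zero. So we can correct $x$ by an element from $E^r_dU$ to make it a cycle. This proves the claim for $r+1$.

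Since $Y$ has finite type, we obtain the required integral class.
\end{proof}

\begin{cor}\label{cor-carrier}
Let $d\equiv2,3$ mod $4$, and take $E=\MSU$ and $X=T_d$. Then every class in $MSO_d(T_d)$ lifts to $F^d_{\alpha(d)}$, and the underlying spectrum of $Z_{\alpha(d)}$ is $(\alpha(d)+1)$-connective.
\end{cor}

\begin{proof}
For even $d$, the spectrum $T_d$ has index $-1$ by lemmas~\ref{lem-spacelike} and~\ref{lem-index}. For odd $d$, the spectrum $T_d=\Sigma T_{d-1}$ has index $0$ by lemmas~\ref{lem-even} and~\ref{lem-susp}. In both cases lemma~\ref{lem-digits}(i) applies. The connectivity statement follows from lemmas~\ref{lem-even} and~\ref{lem-conn}.
\end{proof}

\subsection{Two kinds of generators}
By Wall \cite{Wall}, the $2$-local spectrum $MSO$ is a sum of Eilenberg--Mac Lane spectra. The free part of $MSO_*$ lies in degrees divisible by $4$. The torsion has exponent $2$ and begins in degree $5$. It is the image of the map $\partial\colon MO_{j+1}\to MSO_j$ which takes a manifold to a hypersurface dual to $w_1$.

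The map $\partial$ is obtained by applying $\Phi$ to a map $R\to S^\rho\wedge\MSU$. Namely, send a Real bundle $\xi$ to the Real $SU$-bundle $\xi\oplus(\det\xi)^{-1}$, and include the one Thom space in the other. Moreover $\pi^{C_2}_{(j+1)\rho}R\to MO_{j+1}$ is onto. So each torsion class in $MSO_j$ is the image of the bottom class under $\Phi g$, for some map
\begin{equation}\label{eqn-torsion}
g\colon S^{j\rho}\wedge R\to\MSU .
\end{equation}

\begin{proof}[Proof of theorem~\ref{thm-main}]
Let $\alpha=\alpha(n)$ and $k=n-\alpha-1$. Then $n<2k$, because $n\ge10$. By lemmas~\ref{lem-tate} and~\ref{lem-untwist}, it suffices to show that all of $MSO_n(M)$ is negligible.

Choose maps $\iota\colon H\ZZ\to MSO$ and $H\FF_2\to MO$ extending the units. Multiply $\iota$ by the members of a basis of $MSO_*$ modulo torsion, and choose maps (\ref{eqn-torsion}) for a basis of the torsion. Together these give an equivalence from a sum of Eilenberg--Mac Lane spectra to $MSO$. Therefore $MSO_n(M)$ is generated by classes of two kinds:
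\begin{itemize}
\item[-] classes in the image of $\Phi g\wedge M_+$, with $g$ as in (\ref{eqn-torsion}) and $j\ge5$;
\item[-] products $x\cdot\iota(y)$, where $x\in MSO_j$ with $4\mid j$, and $y\in H_d(M;\ZZ_{(2)})$ with $j+d=n$.
\end{itemize}

For the first kind, apply lemma~\ref{lem-digits}(iii) to $E=S^{j\rho}\wedge R$ and $X=\Sigma^\infty M_+$, which has index $-1$. The class lifts to $F^n_{\alpha+1}$, so it is negligible.

For the second kind, note that $d\equiv2$ or $3$ mod $4$. So $y$ comes from $T_d$, and by naturality we may replace $\Sigma^\infty M_+$ by $T_d$. By lemma~\ref{lem-digits}(i) the class $x$ lifts to $F^j_{\alpha(j)}$ for the pair $(\MSU,S^0)$. By corollary~\ref{cor-carrier} the class $\iota(y)$ lifts to $F^d_{\alpha(d)}$ for the pair $(\MSU,T_d)$. Since $\alpha(j)+\alpha(d)\ge\alpha$, the product of these lifts gives a lift of $x\cdot\iota(y)$ to $F^n_\alpha$. Its image in $\Phi Z_\alpha$ comes from the geometric fixed points of the source of the pairing
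\[ Z_{\alpha(j)}(\MSU,S^0)\wedge Z_{\alpha(d)}(\MSU,T_d)\longrightarrow Z_\alpha(\MSU,T_d). \]
The underlying spectrum of that source is $(\alpha(j)+\alpha(d)+1)$-connective, by lemma~\ref{lem-conn} and corollary~\ref{cor-carrier}. So its truncation $\tau_{\le\alpha}$ is zero, and the lift maps to zero in $V$.
\end{proof}

\begin{rem}
Suppose that $n$ is even and $M$ is not necessarily orientable. Lemmas~\ref{lem-index} and~\ref{lem-digits}(i) lift $[M]$ to $\Phi Z_{\alpha(n)}$. Lemmas~\ref{lem-conn} and~\ref{lem-tate} then give an immersion in $\RR^{2n-\alpha(n)}$ for $n\ge4$. So the first three sections contain an independent proof of Cohen's theorem in even dimensions.
\end{rem}

\begin{rem}\label{rem-left}
For $n$ divisible by $4$ the conclusion of theorem~\ref{thm-main} can fail. If $n\ge4$ is a power of $2$, then $\mathbb CP^{n/2}$ does not immerse in $\RR^{2n-2}$; see \cite{Levine}. Our proof breaks down at the classes of the second kind, because $\Sigma^{4m}DB_m$ is only $\alpha(m)$-connective. We do not know for which multiples of $4$ the conclusion holds. The dimensions $6$ and $7$ are omitted only because they lie outside the range of lemma~\ref{lem-tate}.
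\end{rem}

\end{document}
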